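# Deciding the Common Fragment of LTL and CTL

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *CTL-definability* problem asks whether a given LTL formula, required to hold on all paths, is equivalent to a CTL formula. It goes back to Clarke and Draghicescu (1988). Decision procedures are known for the universal fragment of CTL and for the alternation-free $\mu$-calculus, but to our knowledge none is known for CTL itself. We prove that the problem is decidable and EXPSPACE-complete. We use a notion of *hopefulness* named after a similar one from Almagor and Kupferman's good-enough synthesis. A specification is hopeful at a node if it holds at some node that satisfies the same CTL formulas up to a given depth, and it is definable exactly when, at some depth, hopefulness implies satisfaction. We show that only two finite patterns can prevent this. Both can be detected in a nondeterministic automaton for the negated specification, without determinization.

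## 1 Introduction

*Temporal logics* describe the behavior of a system over time. The linear-time logic LTL describes single computations, and a system satisfies an LTL formula if all its computations do. The branching-time logic CTL attaches a path quantifier to each temporal operator. Neither logic subsumes the other [8], which raises the question of what they have in common.

One direction is well understood. A CTL formula has an LTL equivalent iff it is equivalent to the result of erasing its path quantifiers [5]. The other direction, deciding whether an LTL formula has a CTL equivalent, is a long-standing open problem [5, 10, 15]. Kupferman and Vardi [10] solved it for the more expressive alternation-free $\mu$-calculus, where the criterion is recognizability by a deterministic Büchi automaton. It has also been solved for CTL with past operators [2]. For the less expressive universal fragment ACTL, Maidl [11] gave a characterization and Bojańczyk [3] gave a decision procedure. Bojańczyk also showed that this does not settle the case of CTL: the property that all paths belong to $(ab)^*a(ab)^*c^\omega$ is definable in CTL, but only with existential path quantifiers. Algebraic descriptions of CTL on finite trees are known [4], but they have not led to an algorithm.

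The formula $\mathsf F(p\wedge\mathsf Xp)$, which has no CTL equivalent [8], illustrates what goes wrong. Write $1$ for $\{p\}$ and $0$ for $\emptyset$, and consider the complete graph on two nodes labelled $1$ and $0$. The cycle $10$ visits the whole graph and never fulfils the formula. The cycle $110$ uses the same nodes and fulfils it. A CTL operator can confine a path to a set of nodes, but it cannot prescribe the edges taken between them. We prove that this phenomenon, suitably generalized, accounts for every LTL formula that has no CTL equivalent.

We take the term *hopeful* from a similar notion in *good-enough synthesis* [1]. Almagor and Kupferman call an input sequence *hopeful* if some output sequence completes it to a model of the specification $\psi$, and they study the implication $(\exists O.\psi)\to\psi$. In our setting, the input is what CTL formulas of depth $k$ can observe at a node, and the output is the rest of the structure. Hopefulness is then a CTL property by construction. Thus, instead of building a formula, we have to prove that for some $k$, hopefulness implies satisfaction. We do so by following the set of hopeful residuals of the specification along a path.

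We first define two kinds of *obstructions* and show that each rules out CTL-definability. We then show that in their absence, hopefulness is preserved along paths of any length, and consequently implies satisfaction. This part uses Simon's factorization forests [13], as does the work of Pin and Weil [12] that underlies the ACTL case. Finally, we show that detecting an obstruction is EXPSPACE-complete. As in [1], the algorithm avoids determinization by working with a nondeterministic automaton for the negation. It represents words by the profiles used in Büchi complementation [14].

## 2 Preliminaries

Let $\Sigma=2^{AP}$ for a finite set $AP$ of propositions. A *structure* is a finite directed graph in which each node $v$ has a label $\lambda(v)\in\Sigma$ and at least one successor. The label of a finite path $v_0\cdots v_n$ is $\lambda(v_0)\cdots\lambda(v_{n-1})$. We omit the last node so that labels concatenate when paths do. A *lasso* is an infinite path that consists of a finite path followed by repetitions of a closed path.

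For $L\subseteq\Sigma^\omega$, we write $v\models\mathsf AL$ if all infinite paths from $v$ have labels in $L$. If $L$ is $\omega$-regular and $v\not\models\mathsf AL$, then some lasso witnesses this. Every nonempty $\omega$-regular language contains an ultimately periodic word.

CTL formulas are built from $AP$ by Boolean operators and the temporal operators $\mathsf{EX}$, $\mathsf{EU}$, and $\mathsf{EG}$. A language $L$ is *CTL-definable* if some CTL formula holds at exactly the nodes that satisfy $\mathsf AL$. For languages of LTL formulas, allowing infinite structures makes no difference, since CTL\* has the finite model property [7].

We write $v\equiv_kv'$ if the nodes $v$ and $v'$, possibly of different structures, satisfy the same CTL formulas of temporal depth at most $k$. This equivalence has finitely many classes, each defined by a formula of depth at most $k$. For an equivalence $\sim$ on nodes, a path $P'$ *$\sim$-matches* a path $P$ if every node of $P'$ is equivalent to some node of $P$, and either both paths are infinite, or both are finite and their last nodes are equivalent.

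**Lemma 1.**

1. *If $v\equiv_{k+1}v'$, then every successor of $v$ is $\equiv_k$-equivalent to a successor of $v'$, and every path from $v$ is $\equiv_k$-matched by a finite path or a lasso from $v'$.*
2. *Let $\sim$ refine $\equiv_k$, and let $\lambda(v)=\lambda(v')$. Suppose that every successor of $v$ is $\sim$-equivalent to a successor of $v'$, that every path from $v$ is $\sim$-matched by a path from $v'$, and that the same holds with $v$ and $v'$ exchanged. Then $v\equiv_{k+1}v'$.*

*Proof.* For (1), apply $\mathsf{EX}$, $\mathsf{EU}$, and $\mathsf{EG}$ to the formulas defining the relevant unions of classes. For (2), a match of a witness for $\mathsf{EG}\varphi$ is again a witness. The same is true of $\mathsf E(\varphi\,\mathsf U\,\varphi')$, which holds iff some finite path stays in $\varphi\vee\varphi'$ and ends in $\varphi'$. ∎

Fix an $\omega$-regular language $L$. For a language $q$ and a finite word $x$, let $q\cdot x=\{y:xy\in q\}$. Let $Q=\{L\cdot x:x\in\Sigma^*\}$ be the finite set of *residuals* of $L$, ordered by inclusion. Finite words act on $Q$, and the induced maps form a finite monoid $M$. A word is *idempotent* if its map is.

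We call $L$ *counter-free* if there is $N\ge1$ such that $q\cdot x^N=q\cdot x^{N+1}$ for all $q\in Q$ and $x\in\Sigma^*$. Languages of LTL formulas are counter-free [6].

A residual $q$ is *$k$-hopeful* at $v$ if there is a node $v'\equiv_kv$ with $v'\models\mathsf Aq$. The *hope level* $h(v,q)$ is the least $k$ for which $q$ is not $k$-hopeful at $v$, or $\infty$ if there is no such $k$.

**Lemma 2.** *If, for some $k$, every node at which $L$ is $k$-hopeful satisfies $\mathsf AL$, then $L$ is CTL-definable.*

*Proof.* In this case the nodes satisfying $\mathsf AL$ form a union of $\equiv_k$-classes. ∎

## 3 Obstructions to CTL-Definability

A *tour* consists of a structure $G$, a *base* node $b$, and a nonempty closed path $\pi$ at $b$ that visits all nodes of $G$. It need not traverse all edges. We write $u$ for the label of $\pi$, and $W$ for the set of labels of all closed paths at $b$, including the empty one.

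An *obstruction* for $L$ consists of a residual $q$, a tour, and a nonempty word $w\in W$, such that one of the following holds.

- **Type I.** There is an ultimately periodic word $z$ such that $u^nz\notin q$ and $Wwu^nz\subseteq q$ for all $n\ge1$.
- **Type II.** We have $u^\omega\notin q$ and $Ww^\omega\subseteq q$.

**Example 1.** Take the graph from Section 1, with base $1$, $u=10$, and $q=L$. For $\mathsf F(p\wedge\mathsf Xp)$, the words $w=110$ and $z=0^\omega$ give an obstruction of type I. For $\mathsf{FG}p$, the word $w=1$ gives one of type II. The formula $\mathsf{GF}p$, which is equivalent to $\mathsf{AG\,AF}p$, has no obstruction. Type I is impossible since the formula ignores finite prefixes. For type II, if $u^\omega$ violates the formula, then no node of the tour satisfies $p$. ∎

**Theorem 1.** *A language that has an obstruction is not CTL-definable.*

*Proof.* For every $K$ we construct nodes $v^+\equiv_Kv^-$ with $v^+\models\mathsf Aq$ and $v^-\not\models\mathsf Aq$. This suffices. Indeed, if $q=L\cdot\alpha$, we put a fresh path labelled $\alpha$ before each of the two nodes. By induction on formulas, the first nodes of these paths are $\equiv_K$-equivalent, and only one of them satisfies $\mathsf AL$.

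*The construction.* Let $\kappa$ be a closed path at $b$ with label $w$. We first define a structure $T$, whose nodes we call *positions*. Each position has exactly one successor.

- For type I, $T$ follows $\pi$, then $\kappa$, then $K+1$ copies of $\pi$, and then a lasso labelled $z$.
- For type II, $T$ follows $\pi$ and then enters a cycle that follows $\kappa$. It also has a separate cycle that follows $\pi$.

Each position $i$ outside the lasso for $z$ is a copy of a node $\rho(i)$ of $G$. The *entries* are the positions of the initial copy of $\pi$ and the first position of $\kappa$. Every node of $G$ has a copy that is an entry.

Our structure has nodes $(i,j)$, where $i$ is a position and $0\le j\le K|T|$ is a *counter*. The label of $(i,j)$ is that of $i$. There are two kinds of edges.

- A *step* moves to the next position and keeps the counter.
- A *jump* leads from $(i,j)$ to $(i',j')$ whenever $j'<j$, the position $i'$ is an entry, and $G$ has an edge from $\rho(i)$ to $\rho(i')$.

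Both $v^+$ and $v^-$ have counter $K|T|$. The position of $v^+$ is the first one of $T$. The position of $v^-$ is the first one after $\kappa$ for type I, and the first one of the separate cycle for type II. Both are copies of $b$.

A path from $v^+$ makes finitely many jumps, so its label is in $Wwu^{K+1}z$ or in $Ww^\omega$, according to the type. Hence $v^+\models\mathsf Aq$. The path from $v^-$ without jumps has label $u^{K+1}z$ or $u^\omega$, so $v^-\not\models\mathsf Aq$.

*The equivalence.* For type I, a position is *$k$-late* if it is in the lasso for $z$ or among the $k|u|$ positions before it. For type II, no position is $k$-late. The remaining positions are *$k$-early*. A node is *$k$-high* if its counter is at least $k|T|$.

Let $(i,j)\sim_k(i',j')$ if the two nodes are equal, or if both are $k$-high and one of the following holds: $i=i'$, or $i$ and $i'$ are $k$-early with $\rho(i)=\rho(i')$. Then $v^+\sim_Kv^-$. We prove by induction that $\sim_k$ refines $\equiv_k$ for all $k\le K$. The case $k=0$ is clear.

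Let $k<K$. Call a step *critical* if it leads from a $k$-early position to a $k$-late one. Consider an edge from a $k$-high node $x$ to a node $y$, and a node $x'\sim_kx$ with counter $j'>k|T|$. We can *simulate* the edge from $x'$ as follows.

- For a jump, we jump to $y$ itself if $y$ is not $k$-high, and otherwise to the position of $y$ with counter $j'-1$.
- For a step between $k$-early positions, we jump to an entry that copies the same node of $G$ as the position of $y$, with counter $j'-1$.
- For a step from a $k$-late position, we take a step.
- For a critical step, we take steps until the first $k$-late position.

In each case we reach a node $y'\sim_ky$, and if $y$ is $k$-high, the counter drops by at most one. Only the last case uses intermediate nodes, and these are $k$-high and have $k$-early positions.

Now let $v\sim_{k+1}v'$ be distinct. We verify the conditions of Lemma 1(2). A noncritical edge from $v$ is simulated by one edge from $v'$. If $v$ has a critical step, then its position is $(k+1)$-late, so $v'$ has the same position and can take a step too.

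Consider a finite path $P$ from $v$. If $v$ and $v'$ have the same position, we first copy from $v'$ the steps that $P$ takes before its first jump. Otherwise, the position of $v$ is $(k+1)$-early. In both cases, every critical step in the rest of $P$ is immediately preceded by steps through a full copy of $\pi$. Hence, if such a step is taken at a $k$-high node, then $P$ visits all classes of $k$-high nodes with $k$-early positions. It follows that simulating edges of the rest of $P$ uses only classes visited by $P$.

Take the maximal $k$-high prefix of the rest of $P$, and delete its portions between repeated visits to a $\sim_k$-class. Fewer than $|T|$ edges remain. We simulate them in order, which keeps the counter above $k|T|$. If $P$ continues to a node that is not $k$-high, one more simulated edge reaches that very node, and we copy $P$ from there. This gives a match of $P$.

The same argument handles infinite paths that leave the $k$-high nodes. Any other infinite path eventually takes only steps, and there are three cases.

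- It reaches the lasso for $z$. We match a prefix that ends there, and continue by steps.
- It ends in the cycle $\kappa$. We match a prefix that ends at the last position of $\kappa$, jump to the first position of $\kappa$ while decreasing the counter by one, and continue by steps.
- It stays in the separate cycle. Then it visits all $k$-high classes, and the path from $v'$ without jumps matches it.

Thus $v\equiv_{k+1}v'$. ∎

## 4 From Hopefulness to Satisfaction

In this section we prove the converse of Theorem 1. Throughout it, $L$ is counter-free, with constant $N$, and has no obstruction.

### 4.1 Minimal Residuals

We first show that a tour cannot move a minimal element of a set of residuals that it preserves.

**Lemma 3.** *Consider a tour whose label $u$ is idempotent. Let $Z\subseteq Q\cdot u$ satisfy $Z\cdot W\subseteq Z$, and let $q$ be minimal in $Z$.*

1. *For all $w\in W$, we have $q\cdot w=q$.*
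2. *If $u^\omega\notin q$, then no lasso from the base has its label in $q$.*

*Proof.* Note that $u$ fixes every element of $Z$. We first prove, by induction on length, that every finite path from $b$ extends to a closed path at $b$ whose label fixes $q$. This is clear for the empty path.

Consider a nonempty path from $b$ to a node $y$, with label $p$. Apply the hypothesis to the path without its last edge, append $\pi$, and take the $N$-th power. This gives an idempotent word $t\in W$ that fixes $q$, begins with $p$, and ends with $u$. Let $s$ be the label of a nonempty suffix of $\pi$ that starts at $y$. Then $s$ is a suffix of $t$, and the word $\gamma=tpst$ is in $W$.

We build a new tour from a simple cycle labelled $tttt$. We add one edge, from the last node of the prefix $p$ of the second $t$ to the first node of the suffix $s$ of the third $t$. The closed paths at its base have the labels $\{t^4,\gamma\}^*$. Each such label $g$ satisfies $q\cdot g\gamma^Nt^4=q\cdot\gamma^N$. Hence an ultimately periodic word in $(q\cdot\gamma^N)\setminus q$ would give an obstruction of type I, with $w=\gamma^N$.

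Therefore $q\cdot\gamma^N\subseteq q$, and equality holds by minimality. So $pst\gamma^{N-1}$ fixes $q$, which completes the induction.

It follows that $W$ acts transitively on $O=q\cdot W$. Choose $g\in W$ for which $O\cdot g$ has the fewest elements. For every $w\in W$, the word $wg$ maps $O\cdot g$ into itself, and by the choice of $g$ it permutes this set. As $L$ is counter-free, the permutation is the identity. If $r,r'\in O\cdot g$ and $r\cdot w=r'$, then
$$r=r\cdot wg=r'\cdot g=r'.$$
So $O\cdot g$ is a singleton.

By transitivity, for each $r\in O$ there is thus a nonempty $w\in W$ with $O\cdot w=\{r\}$. An ultimately periodic word in $r\setminus q$ would again give an obstruction of type I. Hence $r\subseteq q$, and so $r=q$. This proves (1).

For (2), suppose that a lasso from $b$ has label $\alpha\beta^\omega\in q$, where $\alpha$ labels a path to a node $x$ and $\beta$ labels a closed path at $x$. Let $\sigma$ label a path from $x$ to $b$, and let $w=\alpha\beta^{2N}\sigma$. If $w^\omega\in q$, then $Ww^\omega\subseteq q$ by (1), which is an obstruction of type II.

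Otherwise, let $q'=q\cdot\alpha\beta^N$, $w_1=\beta^N$, and $w_2=\sigma\alpha\beta^N$. Both $w_1$ and $w_2$ fix $q'$. Moreover, $w_1^\omega\in q'$ and $(w_1w_2)^\omega\notin q'$. Take a simple cycle labelled $w_1w_2$, and add an edge from the last node of $w_1$ to the base. This tour, with $q'$ and $w_1$, is an obstruction of type II. ∎

We apply Lemma 3 in the following form. Let $e\in M$ be idempotent, and let $Z\subseteq Q\cdot e$. Let $X$ be a finite $\Sigma$-labelled graph, whose nodes need not have successors. An *anchoring* of $X$ assigns to each node $x$ nonempty words $p_x$ and $s_x$ such that $p_x\lambda(x)s_x$ acts as $e$. An *excursion* is a word
$$p_x\,\alpha\,\lambda(x')\,s_{x'},$$
where $\alpha$ labels a possibly empty path from $x$ to $x'$ in $X$.

**Lemma 4.** *Suppose that every excursion maps $Z$ into $Z$, and let $q$ be minimal in $Z$.*

1. *Every excursion fixes $q$.*
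2. *Suppose also that all the words $p_x\lambda(x)s_x$ are powers of a word $t$ with $t^\omega\notin q$. If $y$ labels a lasso from $x$ in $X$, then $p_xy\notin q$.*

*Proof.* Take a simple cycle labelled by the concatenation of all the words $p_x\lambda(x)s_x$. Identify each $x$ with the node carrying the displayed letter $\lambda(x)$, and add the edges of $X$. The result is a tour whose label acts as $e$. The label of each closed path at its base is a concatenation of excursions, so Lemma 3 applies.

Each excursion, preceded and followed by some of the words $p_x\lambda(x)s_x$, labels a closed path at the base. Likewise $p_xy$, preceded by some of these words, labels a lasso from the base. Since these words fix all elements of $Z$, both claims follow. ∎

### 4.2 Hope Along Finite Paths

By Lemma 1, if $q$ is $(k+1)$-hopeful at $v$, then $q\cdot\lambda(v)$ is $k$-hopeful at each successor of $v$. We need to show that a very high hope level remains high along a path, however long the path is. A nonstandard model lets us do this without nested estimates.

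We code finite objects by numbers, and take a proper elementary extension of $\mathbb N$ equipped with all its relations. For the rest of Section 4, words, structures, paths, and lassos are those of this model, so their sizes may be nonstandard. The finite sets $\Sigma$, $Q$, and $M$ are unchanged. We use three standard facts [9], where *definable* means first-order definable with parameters.

- First-order statements transfer to the model. This includes Lemmas 1(1) and 4.
- A nonempty definable set of numbers has a least element, and also a greatest one if it is bounded.
- (*Overspill.*) A definable property that holds for all standard numbers holds for some nonstandard number. One that holds for all nonstandard numbers holds for some standard number.

A value is *large* if it is nonstandard or $\infty$. The *hope set* of a node $v$ is
$$H(v)=\{q\in Q: h(v,q)\text{ is large}\}.$$
Equivalently, $H(v)$ consists of the residuals that are $k$-hopeful at $v$ for all standard $k$. We never treat the map $H$ as definable, although any fixed subset of $Q$ may serve as a parameter. The following properties are immediate.

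- **(H1)** If $q\in H(v)$ and $q\subseteq r\in Q$, then $r\in H(v)$.
- **(H2)** If $v\equiv_\ell v'$ for a nonstandard $\ell$, then $H(v)=H(v')$.
- **(H3)** If $q\in H(v)$, then there are a nonstandard $\ell$ and a node $v'\equiv_{\ell+1}v$ with $v'\models\mathsf Aq$.

A path from $v$ to $v'$ with label $\alpha$ is *tame* if $H(v)\cdot\alpha\subseteq H(v')$. Empty paths and single edges are tame, and so is the concatenation of two tame paths.

We also use Simon's theorem [13]: there is a constant $d$, depending only on $M$, such that every nonempty word has a *factorization tree* of height at most $d$. The leaves of such a tree are the letters of the word, and each inner vertex carries the concatenation of the words of its children. An inner vertex either has two children, or has children that all act as one idempotent. The theorem transfers to the model with the same standard $d$.

**Lemma 5.** *Every finite path of the model is tame.*

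*Proof.* We prove by induction on $|C|$ that for every $C\subseteq2^Q$, all paths whose nodes have hope sets in $C$ are tame. For $C=\emptyset$ there are no such paths. Otherwise, let $c$ be an inclusion-minimal member of $C$, and call $v$ a *$c$-node* if $H(v)=c$. By the induction hypothesis, paths with hope sets in $C$ and without $c$-nodes are tame. Assume that some path with hope sets in $C$ is not tame.

*Finding a loss.* In a factorization tree of its label, take a vertex of least height whose path has a subpath that is not tame. Such a vertex exists since heights are standard. It is neither a leaf nor binary. So its path consists of *blocks* $B_1,\dots,B_n$ whose labels act as one idempotent $e$, and all subpaths of each block are tame.

Let $B_i$ lead from $v_{i-1}$ to $v_i$, let $Z_i=H(v_i)\cap(Q\cdot e)$, and fix a nonempty word $t$ that acts as $e$. Since the blocks are tame,
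$$Z_i\subseteq H(v_i)\cdot e\subseteq Z_{i+1}\qquad\text{for all }i<n.\tag{1}$$
This does not give $Z_0\subseteq Z_n$, as $n$ may be nonstandard.

A *loss* is a triple $(i,j,q)$ with $i<j$ and $q\in Z_i\setminus Z_j$. A loss exists. Indeed, after removing partial blocks from the ends of the subpath that is not tame, we find $i<j$ and $r\in H(v_i)$ with $r\cdot e\notin H(v_j)$. Then $(i+1,j,r\cdot e)$ is a loss.

*Normalizing the loss.* Choose a loss $(i,j,q)$ for which $Z_i\cap\dots\cap Z_j$ is maximal. Discard the blocks outside it, and renumber so that it is $(0,n,q)$. Let
$$I=\{i:q\in Z_0\cap\dots\cap Z_i\}.$$
The set $I$ is an initial segment that contains $0$ and omits $n$. By (1), it is closed under successor.

For $i<j$ in $I$ we have $Z_i\subseteq Z_j$. Otherwise there would be a loss between $i$ and $j$ whose intersection contains both the chosen intersection and $q$, contrary to maximality. Hence, after discarding an initial sequence of blocks, we may assume that $Z_i$ is one fixed set $Z$ for all $i\in I$. Replace $q$ by a minimal element of $Z$ contained in it. By (H1), the set $I$ is unchanged, and still $q\notin Z_n$.

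Let $n_k$ be the least index with $h(v_{n_k},q)<k$, if there is one. For every nonstandard $k$, this index exists and lies in $I$. By (1), the following definable statement therefore holds for every nonstandard $k$:

> $n_k$ exists, and $h(v_i,r)<k$ for all $i\le n_k$ and all $r\in Q$ with $r\cdot e\notin Z$.

By overspill it holds for some standard $k$. Replacing $n$ by this $n_k$ preserves $I$ and the property $q\notin Z_n$, and gives
$$H(v_i)\cdot e\subseteq Z\qquad\text{for all }i\le n.\tag{2}$$

Finally, consider the definable function
$$\eta(i)=\max\{h(v_i,r):r\cdot e=q\}.$$
The value $\eta(0)$ is large. By (1), if $i<n$ and $\eta(i)$ is large, then $q\in Z_{i+1}$. In particular, $\eta(n-1)$ is standard. We distinguish two cases.

*Case 1: some block $B_i$ with $i\in I$ contains a $c$-node.* Split the label of $B_i$ at this node as $ps$. Since subpaths of blocks are tame, $Z\cdot p\subseteq c$. Let $B_j$ be any block that contains a $c$-node, and split its label there as $p's'$. Then $c\cdot s'\subseteq H(v_j)$. By (2), the word $ttps'tt$ maps $Z$ into $Z$.

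Let $X$ be a single edge from $x$ to $x'$, labelled and anchored so that
$$p_x\lambda(x)=ttp,\qquad s_x=st,\qquad p_{x'}=tp',\qquad\lambda(x')s_{x'}=s'tt.$$
Its excursions are $ttps'tt$ and two words that act as $e$. Lemma 4 gives $(q\cdot ps')\cdot e=q$. As $q\cdot ps'\in H(v_j)$, we conclude that $\eta(j)$ is large whenever $B_j$ contains a $c$-node.

Consider the following definable statement about $k$:

> $k\le\eta(0)$, and $k\le\eta(j)$ whenever $B_j$ contains a node $x$ with $h(x,r)<k$ for all $r\notin c$.

For standard $k$, such a node $x$ has $H(x)\subseteq c$, so it is a $c$-node by the minimality of $c$. Thus the statement holds for all standard $k$, and hence for some nonstandard $k$.

Let $j\le n-1$ be the greatest index with $\eta(j)\ge k$. Then $j<n-1$, and $B_{j+1},\dots,B_{n-1}$ contain no $c$-node. By the induction hypothesis, their concatenation is tame. Since $\eta(j)$ is large, we get $q\in H(v_{n-1})$. So $\eta(n-1)$ is large, a contradiction.

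*Case 2: no block $B_i$ with $i\in I$ contains a $c$-node.* By (H3), there are a nonstandard $\ell$ and a node $x_0\equiv_{\ell+1}v_0$ with $x_0\models\mathsf Aq$. We claim that $\eta(i)>\ell$ for all $i\in I$.

Fix $i\in I$. By Lemma 1, the path $B_1\cdots B_i$ is $\equiv_\ell$-matched by a path $x_0\cdots x_m$. For each $j$, choose a nonfinal node $y_j\equiv_\ell x_j$ of one of the blocks $B_1,\dots,B_{i+1}$, such that $y_0$ and $y_m$ are first nodes of blocks. Taking the earliest suitable occurrence makes the choice definable. By (H2), the path $x_0\cdots x_m$ has hope sets in $C\setminus\{c\}$, so all its subpaths are tame.

Let $X$ be this path, viewed as a graph with $m+1$ distinct nodes. Split the label of the block of $y_j$ as $p\lambda(y_j)s$, and anchor $x_j$ by the words $tp$ and $st$. An excursion from $x_j$ to $x_{j'}$ acts on $Z$ in three stages.

1. Its initial word maps $Z$ into $H(y_j)=H(x_j)$.
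2. The path in $X$ maps $H(x_j)$ into $H(x_{j'})=H(y_{j'})$.
3. The rest of the block of $y_{j'}$, followed by $t$, maps $H(y_{j'})$ into $Z$, by (2).

So Lemma 4 applies. Let $\alpha$ be the label of $x_0\cdots x_m$, and let $r=q\cdot\alpha$. The excursion from $x_0$ to $x_m$ acts as $t\alpha t$, so $r\cdot e=q$. Moreover, $x_m\models\mathsf Ar$ and $x_m\equiv_\ell v_i$. Thus $h(v_i,r)>\ell$, which proves the claim.

Now let $i$ be the least index with $\eta(i)\le\ell$. It exists because $\eta(n-1)$ is standard. All earlier values of $\eta$ are large, so $q\in Z_0\cap\dots\cap Z_i$. Hence $i\in I$, contradicting the claim. ∎

### 4.3 Hope Along Infinite Paths

It remains to handle violations that show up only in the limit.

**Theorem 2.** *A counter-free $\omega$-regular language is CTL-definable iff it has no obstruction.*

*Proof.* One direction is Theorem 1. For the other, assume that $L$ has no obstruction and is not CTL-definable. By Lemma 2, for every $k$ there is a node at which $L$ is $k$-hopeful and from which some lasso has a label outside $L$.

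Transfer this statement to the model and take a nonstandard $k$. We get a node $v$ with $L\in H(v)$ and a lasso from $v$ with label $\alpha t^\omega\notin L$, where $t$ labels a closed path at a node $b$. By repeating the closed path, we may assume that $t$ acts as an idempotent $e$.

Let $Z=H(b)\cap(Q\cdot e)$. By Lemma 5, we have $H(b)\cdot e\subseteq Z$ and $L\cdot\alpha t\in Z$. Let $q$ be a minimal element of $Z$ contained in $L\cdot\alpha t$. Then $t^\omega\notin q$. By (H3), there are a nonstandard $\ell$ and a node $x_0\equiv_{\ell+1}b$ with $x_0\models\mathsf Aq$.

In the structure of $x_0$, let $X$ be the subgraph induced by the nodes that are $\equiv_\ell$-equivalent to nodes of the closed path. For $x\in X$, split $t$ as $p\lambda(x)s$ at the first node equivalent to $x$, and let $p_x=tp$ and $s_x=st$. In particular, $p_{x_0}=t$. By Lemma 5 and (H2), an excursion from $x$ to $x'$ maps $Z$ successively into $H(x)$, $H(x')$, $H(b)$, and $Z$.

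By Lemma 1, there is a lasso from $x_0$ in $X$. Let $y$ be its label. Lemma 4(2) gives $ty\notin q$. As $q\cdot t=q$, we have $y\notin q$, contradicting $x_0\models\mathsf Aq$. ∎

## 5 Deciding CTL-Definability

Obstructions range over tours of unbounded size. However, the only requirement that involves all closed paths of the tour is universal. It can therefore be checked by following sets of states of an automaton for the complement.

**Theorem 3.** *The CTL-definability problem for LTL is EXPSPACE-complete.*

*Proof. Upper bound.* Let $L$ be the language of an LTL formula $\psi$. Construct a nondeterministic Büchi automaton $\mathcal A$ for $\neg\psi$ of size $2^{O(|\psi|)}$ [16]. Let $\delta(R,x)$ be the set of states reachable from a set $R$ on a word $x$.

The *profile* $[x]$ records, for every two states, whether there is a run on $x$ between them, and whether some such run visits an accepting state. Profiles form a finite monoid, and $[x]$ and $[y]$ determine from which states $xy^\omega$ is accepted.

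We claim that $L$ has an obstruction iff there exist:

- a set $S$ that is reached from the set of initial states on some word $\alpha$;
- a nonempty word $t$ with an idempotent profile;
- a nonempty word $w=a_0\cdots a_{m-1}$, and sets $R_0,\dots,R_m$ with $S\subseteq R_0=R_m$;
- words $p_i,s_i$ for $i<m$, with $p_0$ empty,

such that for all $i<m$,
$$[p_ia_is_i]=[t],\quad\delta(R_0,p_i)\subseteq R_i,\quad\delta(R_i,a_i)\subseteq R_{i+1},\quad\delta(R_i,a_is_i)\subseteq R_0,\tag{3}$$
and one of the following holds.

- **(I)** For some ultimately periodic $z$, the word $tz$ is accepted from some state of $S$, and $wtz$ from no state of $R_0$.
- **(II)** The word $t^\omega$ is accepted from some state of $S$, and $w^\omega$ from no state of $R_0$.

Given an obstruction with $q=L\cdot\alpha$, replace $\pi$ by a power so that $[u]$ is idempotent, and let $t=u$. Let $x_0\cdots x_m$ be a closed path at $b$ with label $w$. Let $R_i$ be the union of the sets $\delta(S,g)$ over all labels $g$ of paths from $b$ to $x_i$. Obtain $p_i$ and $s_i$ by splitting $u$ at the first visit of $\pi$ to $x_i$. All the conditions hold.

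Conversely, given these data, take a simple cycle labelled $u=\prod_{i<m}p_ia_is_i$, whose base is the node of $a_0$. Add an edge from the node of each $a_i$ to that of $a_{(i+1)\bmod m}$. This is a tour with $w\in W$, and $[u^n]=[t]$ for all $n\ge1$. By (3), the label of any path from the base to the node of $a_i$ maps $R_0$ into $R_i$. Hence $\delta(S,g)\subseteq R_0$ for all $g\in W$. So (I) or (II) gives an obstruction of the same type, with $q=L\cdot\alpha$.

The condition can be checked nondeterministically in space polynomial in $\mathcal A$. We guess $S$, $R_0$, and $[t]$. We then guess the tuples $(a_i,R_{i+1},[p_i],[s_i])$ one at a time, checking (3) and keeping only the current set and the profile of the prefix of $w$. We represent $z$ by two profiles. Whenever a set or a profile must come from a word, we guess the word letter by letter. Savitch's theorem and Theorem 2 give membership in EXPSPACE.

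*Lower bound.* We use the EXPSPACE-complete problem of tiling a corridor of exponential width [17]. An instance consists of a finite set of tiles, relations $\mathit{Hor}$ and $\mathit{Ver}$ on it, tiles $d_{\rm in}$ and $d_{\rm fin}$, and a number $m\ge1$ in unary.

A *cell* is a pair $(d,i)$ of a tile and an index $0\le i<2^m$. A word of cells is *framed* if it starts with $\mathit{in}=(d_{\rm in},0)$ and ends with $\mathit{fin}=(d_{\rm fin},2^m-1)$. Adjacent cells $(d,i)(d',i')$ *fit* if $i'=(i+1)\bmod2^m$, and either $i'=0$ or $(d,d')\in\mathit{Hor}$. A *solution* is a framed word in which adjacent cells fit and tiles at distance $2^m$ are related by $\mathit{Ver}$.

Our letters are the cells, a separator $\#$, and an end marker $\dashv$. We encode them with polynomially many propositions, including index bits $b_1,\dots,b_m$, so that every assignment denotes a letter. Let $L$ consist of the words that contain $\dashv$ and whose prefix $x$ before the first $\dashv$ satisfies the following.

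- **(L1)** Adjacent cells fit.
- **(L2)** Whenever $2^m+1$ consecutive cells are followed by $\#$, the first and last of their tiles are related by $\mathit{Ver}$.
- **(L3)** The word $x$ has a suffix $\#f\#x'$, where $f$ is framed and every cell in $x'$ is followed by $\#$.

The language $L$ has an LTL formula of polynomial size. Let $\theta_1$ state that the current and next letters fit if both are cells. Let $\mathit{zero}$ and $\mathit{mid}$ describe the cells with zero and nonzero index, and let $\mathit{last}(\varphi)=\mathit{cell}\,\mathsf U\,(\mathit{cell}\wedge\varphi\wedge\mathsf X\#)$. Define
$$\theta_2=\Big(\mathit{cell}\wedge\bigwedge_i\big(b_i\leftrightarrow\mathit{last}(b_i)\big)\wedge\mathsf X\big(\mathit{mid}\,\mathsf U\,(\mathit{zero}\wedge\mathsf X(\mathit{mid}\,\mathsf U\,\#))\big)\Big)\to\bigvee_{(d,d')\in\mathit{Ver}}\big(d\wedge\mathit{last}(d')\big),$$
$$\theta_3=\#\wedge\mathsf X\Big(\mathit{in}\wedge\mathit{last}\big(\mathit{fin}\wedge\mathsf X((\#\vee(\mathit{cell}\wedge\mathsf X\#))\,\mathsf U\dashv)\big)\Big).$$
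Under (L1), the premise of $\theta_2$ says that the current cell is followed by exactly $2^m$ cells and then $\#$. So $L$ is defined by
$$\big((\theta_1\wedge\theta_2)\,\mathsf U\dashv\big)\wedge\big((\neg{\dashv})\,\mathsf U\,\theta_3\big).$$
We prove that $L$ has an obstruction iff the instance has a solution. This suffices, by Theorem 2 and the closure of EXPSPACE under complement.

Given a solution $c_1\cdots c_l$, take a simple cycle labelled $u=\#c_1\#c_2\cdots\#c_l$, and add an edge from $c_i$ to $c_{i+1}$ for each $i<l$. Let $w=\#c_1\cdots c_l$ and $z=\#{\dashv}^\omega$. The words $u^nz$ violate (L3). The words in $Wwu^nz$ satisfy (L3). They also satisfy (L1) and (L2), since each of their factors of cells is a factor of the solution. This is an obstruction of type I, with $q=L$.

Conversely, consider an obstruction with $q=L\cdot\alpha$. For both types, $q\cdot u$ is neither empty nor universal. So $\dashv$ does not occur in $\alpha u$, and hence labels no node of $G$. Then $\alpha w^\omega\notin L$, so the obstruction has type I.

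Let $y$ be the prefix of $z$ before its first $\dashv$, and let $n=2^m+2$. The word $x_1=\alpha u^nwu^ny$ satisfies (L1)–(L3), and the word $x_0=\alpha u^ny$ does not. Every factor of $x_0$ of length at most $n$ occurs in $x_1$, so $x_0$ violates (L3). Let $\#f\#x'$ be the suffix of $x_1$ given by (L3). It is not a suffix of $u^ny$, so it starts before the second $u^n$. We make three observations.

1. The word $u$ contains $\#$. Otherwise neither does $w$, and $u^nwu^n$ lies inside $f$. Replacing it by $u^n$ leaves $f$ framed, so $x_0$ would satisfy (L3).
2. Every cell of $u^\omega$ is followed by $\#$. Otherwise $u^n$ contains two pairs of adjacent cells with a $\#$ between them, whereas in $\#f\#x'$ all such pairs lie in $f$.
3. The factor $f$ lies inside $u^nwu^n$. By the second observation, it ends no later than the first letter of the second $u^n$. If it started in $\alpha$, then $\#f\#$ would lie inside $\alpha u^n$, and every later cell of $x_0$ would be followed by $\#$. Again $x_0$ would satisfy (L3).

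Thus $f$ is read along a path of $G$ on which every node has a successor labelled $\#$. Since $G$ is strongly connected, for each nonempty prefix $f'$ of $f$, the word $f'\#$ is a factor of a word in $W$. Applying (L1) and (L2) to the words in $\alpha Wwuz$ shows that $f$ is a solution. ∎

**Remark 1. [Computing the Formula]** When $\psi$ has no obstruction, an equivalent CTL formula can be computed. We enumerate CTL formulas and test each for equivalence with $\mathsf A\psi$, using the decidability of CTL\* [7]. By Theorem 2, the search terminates. ∎

**Remark 2. [Arbitrary $\omega$-Regular Languages]** On structures in which each node has one successor, a CTL formula acts as an LTL formula. So a CTL-definable $\omega$-regular language agrees with an LTL language on ultimately periodic words, and hence equals it. Therefore an $\omega$-regular language is CTL-definable iff it is counter-free and has no obstruction. Both conditions are decidable. ∎

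## 6 Discussion

We characterized the linear-time properties that CTL can express, and showed that recognizing them among LTL formulas is EXPSPACE-complete. Hopefulness supplied the candidate formula, so the work lay in proving that this candidate is correct at some depth.

Our proof does not estimate that depth. The translation requires at least an exponential blow-up, already for $\mathsf G\neg p_1\vee\dots\vee\mathsf G\neg p_n$ [18], and we leave its exact cost open.

We also do not decide CTL-definability for arbitrary CTL\* formulas. Our argument uses the fact that a requirement on all paths passes from a node to each of its successors as a single residual. With nested path quantifiers, a requirement may be divided among the successors, and hope would have to be followed along subtrees rather than paths.

## References

1. S. Almagor and O. Kupferman. Good-enough synthesis. In *Proc. CAV*, LNCS 12225, pages 541–563, 2020.
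2. M. Benerecetti, D. Della Monica, A. Matteo, F. Mogavero, and G. Puppis. Deciding the common fragment of CTL with past and LTL. Preprint, 2026.
3. M. Bojańczyk. The common fragment of ACTL and LTL. In *Proc. FoSSaCS*, 2008.
4. M. Bojańczyk, H. Straubing, and I. Walukiewicz. Wreath products of forest algebras, with applications to tree logics. *Logical Methods in Computer Science*, 8(3), 2012.
5. E.M. Clarke and I.A. Draghicescu. Expressibility results for linear-time and branching-time logics. In *Proc. REX Workshop*, LNCS 354, 1988.
6. V. Diekert and P. Gastin. First-order definable languages. In *Logic and Automata: History and Perspectives*. Amsterdam University Press, 2008.
7. E.A. Emerson. Temporal and modal logic. In *Handbook of Theoretical Computer Science*, volume B. Elsevier, 1990.
8. E.A. Emerson and J.Y. Halpern. "Sometimes" and "not never" revisited: On branching versus linear time temporal logic. *Journal of the ACM*, 33(1), 1986.
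9. R. Kaye. *Models of Peano Arithmetic*. Oxford University Press, 1991.
10. O. Kupferman and M.Y. Vardi. From linear time to branching time. *ACM Transactions on Computational Logic*, 6(2), 2005.
11. M. Maidl. The common fragment of CTL and LTL. In *Proc. FOCS*, 2000.
12. J.-É. Pin and P. Weil. Polynomial closure and unambiguous product. *Theory of Computing Systems*, 30(4), 1997.
13. I. Simon. Factorization forests of finite height. *Theoretical Computer Science*, 72(1), 1990.
14. A.P. Sistla, M.Y. Vardi, and P. Wolper. The complementation problem for Büchi automata with applications to temporal logic. *Theoretical Computer Science*, 49, 1987.
15. M.Y. Vardi. Branching vs. linear time: Final showdown. In *Proc. TACAS*, 2001.
16. M.Y. Vardi and P. Wolper. Reasoning about infinite computations. *Information and Computation*, 115(1), 1994.
17. P. van Emde Boas. The convenience of tilings. In *Complexity, Logic, and Recursion Theory*. Marcel Dekker, 1997.
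18. T. Wilke. CTL⁺ is exponentially more succinct than CTL. In *Proc. FSTTCS*, 1999.
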